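# The Gromov–Lawson–Thurston inequality for geometrically finite real and complex hyperbolic disc bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gromov, Lawson and Thurston conjectured in 1988 that a disc bundle over a closed surface satisfies $|e|\le|\chi|$ if it carries a complete hyperbolic metric. We prove this inequality, and its complex hyperbolic analogue, for all geometrically finite structures. The proof counts minimal surfaces whose boundary lies on a convex hypersurface.

## 1. Introduction

Let $\Sigma$ be a closed oriented surface with Euler characteristic $\chi<0$, and let $E\to\Sigma$ be the oriented open disc bundle with Euler number $e$. Gromov, Lawson and Thurston [GLT] conjectured that $|e|\le|\chi|$ whenever $E$ has a complete real hyperbolic metric. Anan'in, Grossi and Gusevskii [AGG] extended the conjecture to complex hyperbolic metrics.

**Previous results.** In the real case, Luo [Lu] realized $|e/\chi|=1/2$ in genus two, and Anan'in and Chiovetto [AC] realized $3/5$. The best established upper bound is Kapovich's $|e|\le\exp\exp(10^8|\chi|)$; see [K1] and [AC, §1.2]. Marenich [Ma] announced a proof of the real inequality, but the later literature [K2, AC] treats the problem as open, and we do not use that paper. Kuiper [Ku] showed that the inequality fails for hyperbolic 4-manifolds that are merely homotopy equivalent to $\Sigma$.

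Complex hyperbolic examples appear in [GKL, AGG, Br]. Botós and Grossi [BG] found thousands more, all with $-1\le e/\chi\le 1/2$. For Stein structures on $E$, the adjunction inequality [LM] gives $e+\frac32|\tau|\le|\chi|$, where $\tau$ is the Toledo invariant. It gives no lower bound on $e$.

**Theorem A.** *If $E$ is homeomorphic to a geometrically finite real hyperbolic 4-manifold, then $|e|<|\chi|$.*

In particular $T\Sigma$ has no such structure. By Luo's example the bound is sharp in genus two.

Give $\mathbb H^2_{\mathbb C}$ holomorphic curvature $-4$ and Kähler form $\omega$, so that $\tau=\frac2\pi\int_\Sigma\omega$.

**Theorem B.** *Suppose $E$ is homeomorphic, preserving orientation, to a manifold $\mathbb H^2_{\mathbb C}/\Gamma$ with $\Gamma<\mathrm{PU}(2,1)$ geometrically finite. Then*
$$e^2+\tfrac34\tau^2\le\chi^2,\qquad e\ge\chi+\tfrac12|\tau|,\qquad e>\chi .$$

The first inequality is an equality for $\mathbb C$-Fuchsian groups ($e=\chi/2$, $|\tau|=|\chi|$) and for $\mathbb R$-Fuchsian groups ($e=-\chi$, $\tau=0$). For the latter sign, which corrects the Euler number formula of [GKL], see [Bo].

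Both theorems come from a statement in variable curvature. Call a compact connected oriented Riemannian 4-manifold *convex* if its sectional curvature is negative and its boundary has positive definite second fundamental form. For an oriented plane $P=v_1\wedge v_2$, completed to a positive orthonormal basis, put
$$K(P)=\langle R(v_1,v_2)v_2,v_1\rangle,\qquad K^\perp(P)=\langle R(v_1,v_2)v_4,v_3\rangle .$$

**Theorem C.** *Let $W$ be convex, with interior homeomorphic to $E$ preserving orientation. Then there is a finite measure $V$ on the bundle of oriented 2-planes of $W$ such that $\int\phi(P)\,dV=\int_\Sigma\phi$ for every closed 2-form $\phi$, and, for both signs,*
$$2\pi(\chi\pm e)\le\int (K\pm K^\perp)\,dV .$$
*If the sectional curvature lies in $[-\Lambda,-1]$, then $|e|\le\max\{1,\frac23(\Lambda-1)\}\,|\chi|$.*

We do not treat geometrically infinite structures, nor the converse question of which Euler numbers occur.

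**Method.** For an embedded minimal surface, such inequalities follow from the Gauss and Ricci equations [CT, FP]. But a minimal surface homotopic to the zero section may have double points, so its normal Euler number need not be $e$.

Fine [F], using degree theory in the manner of Tomi and Tromba [TT], showed that every unknot in $\partial\mathbb H^4$ bounds a minimal disc with self-linking number zero. We prove a higher genus analogue, Theorem D, and apply it to long pieces of a cyclic cover of $\Sigma$. To start the continuity argument, we use the light bulb trick to turn the boundary curve into the edge of a thin, highly twisted ribbon. A sharp estimate shows that only a surface following the ribbon can absorb that much twisting.

## 2. Minimal surfaces with boundary on a convex hypersurface

Let $W$ be convex, with boundary $Y$ and inward unit normal $\mathbf n$.

We regard $W$ as a convex subset of a complete manifold $W^+$ of pinched negative curvature. To construct $W^+$, extend the metric to $Y\times[0,\infty)$ as $dr^2+g_r$, with $g_r$ eventually constant. Then multiply $g_r$ by $f^2$, where $f$ is a convex smoothing of $\cosh(\beta\max(r,0))$ equal to $1$ for $r\le0$. For large $\beta$ the curvature stays negative: where $f$ is close to $1$ the terms in $f',f''$ have the right sign, and elsewhere they dominate.

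A suitable function $\rho$ of the signed distance to $Y$ is smooth and convex on $W^+$, with $W=\{\rho\le0\}$, $\nabla\rho=-\mathbf n$ on $Y$, and $\nabla^2\rho>0$ near $Y$.

Let $S$ be a compact connected oriented surface with $\partial S\neq\emptyset$ and $\chi(S)<0$. Let $\iota:S\to Y$ be an embedding **that induces an isomorphism $\pi_1S\to\pi_1W$**. Let $L=\iota(\partial S)$, with unit tangent $\mathbf t$ and curvature vector $\mathbf k$. Let $\mu$ be a unit normal field of $\iota(S)$ in $Y$.

Fix a smooth section $\mathcal T$ of the projection from complex structures on $S$ to Teichmüller space [ES]. Its dimension is $-3\chi(S)$. A *solution* for $\iota$ is a pair $(j,u)$, where $j\in\mathcal T$ and $u:(S,\partial S)\to(W,L)$ is smooth, weakly conformal, harmonic, and homotopic to $\iota$ as a map of pairs. Integrals over $S$ use the induced metric.

The function $\rho\circ u$ is subharmonic and not identically zero. By the Hopf lemma, $u$ has no boundary branch points, it maps $\partial S$ diffeomorphically onto $L$, and its inward conormal $\nu$ satisfies $\langle\nu,\mathbf n\rangle>0$. Integrating $\Delta(\rho\circ u)$ gives, for a fixed collar $\mathcal C$ of $Y$,
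$$\operatorname{Area}(u^{-1}\mathcal C)\le C\int_L\langle\nu,\mathbf n\rangle. \tag{1}$$

The tangent and normal bundles $T_u,N_u$ extend smoothly across the branch points. Let $b(u)$ be the total branching order. Since $\nu\notin TY$, the projection of $\mu$ to $N_u$ is nowhere zero on $\partial S$. Let $e^\perp(u)$ be the Euler number of $N_u$ relative to this section. Call the solution *balanced* if $|e^\perp(u)|\le b(u)$.

Call $\iota$ a *page* if every properly embedded arc in $\iota(S)$ is the transverse intersection of $\iota(S)$ with an embedded 2-sphere in $Y$.

**Theorem D.** *Every page has a balanced solution.*

This is proved in §§3–4. We first record three formulas. For positive orthonormal bases $v_1,v_2$ of $T_u$ and $v_3,v_4$ of $N_u$, the twistor lifts are
$$J^\pm=(v_1\wedge v_2\pm v_3\wedge v_4)/\sqrt2 .$$
Put $\kappa_\pm=|\mathrm{II}(v_1,v_2)\mp i\,\mathrm{II}(v_1,v_1)|$, where $i$ is the quarter turn of $N_u$. Differentiation gives $|\nabla_vJ^\pm|=\kappa_\pm|v|$. By the Gauss and Ricci equations, the curvatures of $T_u$ and $N_u$ satisfy
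$$K_u\pm K_u^\perp=K\pm K^\perp-\kappa_\pm^2. \tag{2}$$

Let $F=(F_1,\dots,F_4)$ be a positive orthonormal frame field near $L$, with $F_1=\mathbf t$ and $F_2=\mathbf n$ on $L$. Let $m$ be the total winding number of $\mu$ along $L$ in the $(F_3,F_4)$-plane. Write
$$\nu=\cos\theta\,F_2+\sin\theta\,(\cos\varphi\,F_3+\sin\varphi\,F_4),\qquad B=\int_L(1-\cos\theta)\,d\varphi .$$

**Lemma 1.** *Every solution satisfies the following, with universal constants.*

(a) $2\pi(\chi(S)+b)=\int K-\frac12\int(\kappa_+^2+\kappa_-^2)+\int_L\langle\mathbf k,\nu\rangle$.

(b) $2\pi e^\perp=\int K^\perp-\frac12\int(\kappa_+^2-\kappa_-^2)+2\pi m-B+O\big(\int_L|\nabla F|\big)$.

(c) *Let $\zeta:S\to[0,1]$ be Lipschitz and equal to $1$ on $\partial S$, with $F$ defined on $u(\operatorname{supp}\zeta)$. Put $\lambda_\pm=\kappa_\pm+C|\nabla F|$. Then for each sign*
$$|B|\le\int\big(|\nabla\zeta|\,\lambda_\pm+\zeta\lambda_\pm^2\big).$$

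*Proof.* Part (a) is Gauss–Bonnet combined with (2).

For (b), let $\mathcal R$ be the rotation in the plane of $\mathbf n$ and $\nu$ that takes $\mathbf n$ to $\nu$. Then $(\mathcal RF_3,\mathcal RF_4)$ frames $N_u|_{\partial S}$, and
$$\langle\nabla_{\mathbf t}\mathcal RF_3,\mathcal RF_4\rangle=-(1-\cos\theta)\varphi'+O(|\nabla F|).$$
The projection of $\mu$ has positive inner product with $\mathcal R\mu$, which winds $m$ times in this frame. Now apply Gauss–Bonnet to $N_u$ and use (2).

For (c), the maps $\nu^\pm=(\sqrt2\langle J^\pm,F_1\wedge F_i\rangle)_{i=2,3,4}$ take values in $S^2$. They equal $\nu$ on $\partial S$ and satisfy $|d\nu^\pm(v)|\le\lambda_\pm|v|$. The Lipschitz form $\alpha=(1-|\cos\theta|)\,d\varphi$ on $S^2$ has $|\alpha|\le1$, and $|d\alpha|=1$ almost everywhere. Since $\cos\theta>0$ on $\partial S$, Stokes' theorem gives $B=\int_S d(\zeta\,(\nu^\pm)^*\alpha)$. ∎

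## 3. The continuity argument

Let $\iota_t$, $0\le t\le1$, be an isotopy of $\iota$ in $Y$, with boundary curves $L_t$.

**Lemma 2.** *The set of $(t,j,u)$ such that $(j,u)$ is a solution for $\iota_t$ is compact in $C^\infty$.*

*Proof.* The areas are bounded by Lemma 1(a). By $\pi_1$-injectivity, images of essential loops have length bounded below. So do images of essential arcs, since a short arc with ends on $L_t$ is homotopic into $L_t$. By the length–area inequality, $(S,j)$ contains no essential annulus or rectangle of large modulus.

Take a sequence of solutions. By Mumford's theorem for the double of $S$, after passing to a subsequence there are diffeomorphisms $h_i$ with $h_i^*j_i$ convergent. The harmonic maps $u_i\circ h_i$ have bounded energy and negatively curved target, so they subconverge in the interior. They are therefore eventually homotopic to one another. Since $\iota_*$ is an isomorphism, the $h_i$ are eventually isotopic to one another. Hence $j_i$ converges in $\mathcal T$.

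The Courant–Lebesgue lemma surrounds each point by a small circle or crosscut with short image. For a crosscut, the boundary arc that it cuts off maps to a short arc of $L_t$; otherwise a component of $L_t$ would be null-homotopic. Distance functions on the universal cover are convex, so the enclosed disc has small image. Thus the $u_i$ are equicontinuous.

In Fermi coordinates $(x,y)\in\mathbb R\times\mathbb R^3$ along $L_t$, conformality gives the boundary conditions $y=0$ and $\partial_\nu x=0$. Also $|\Delta u_i|\le C|du_i|^2$. If $\max|du_i|\to\infty$, rescale the domain at a maximum point so that this maximum is $1$. Linear estimates then give $C^{1,\alpha}$ bounds, while the oscillation tends to zero, a contradiction. So the gradients are bounded, and Schauder estimates finish the proof. ∎

**Proposition 3.** *Suppose $\iota_0$ has exactly one balanced solution. Suppose it is immersed and has no nonzero normal Jacobi field vanishing on $\partial S$. Then $\iota_1$ has a balanced solution.*

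*Proof.* The number $e^\perp$ can jump when branch points appear. We handle this with the classical spinor form of the Weierstrass representation.

**Step 1: the equations.** Let $\mathcal H$ be the set of $(t,j,u)$ such that $u:(S,\partial S)\to(W^+,L_t)$ is harmonic, of Sobolev class $H^4$, and homotopic to $\iota_t$. Such maps lie in $W$ by the maximum principle. In negative curvature the Dirichlet problem for the linearized harmonic map equation is uniquely solvable. So $\mathcal H$ is a Hilbert manifold, locally parametrized by $t$, $j$ and the boundary values.

Let $\Omega$ be the canonical bundle of $(S,j)$. Let $\mathcal F$ and $\mathcal Q$ be the spaces of $H^3$ holomorphic sections of $u^*T_{\mathbb C}W\otimes\Omega$ and of $\Omega^2$. On a surface with boundary, every Cauchy–Riemann operator $H^3\to H^2$ is onto. Hence such spaces of holomorphic sections form smooth Hilbert bundles. We have $\partial u\in\mathcal F$, and the solutions are the zeros of the Hopf differential $Q=g(\partial u,\partial u)\in\mathcal Q$.

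Since $W$ is homotopy equivalent to a graph, it is spin. So $T_{\mathbb C}W=\mathbb S^+\otimes\mathbb S^-$, and the null vectors are the decomposable tensors. Fix a space $\mathcal A$ of smooth closed real 1-forms that maps isomorphically to $H^1(S;\mathbb R)$. Consider tuples $(t,j,u,a,\psi^+,\psi^-)$ where:

- $(t,j,u)\in\mathcal H$ and $a\in\mathcal A$;
- $\psi^+$ and $\psi^-$ are $H^3$ sections of $u^*\mathbb S^+$ and $u^*\mathbb S^-\otimes\Omega$, holomorphic for $\nabla+ia$ and $\nabla-ia$ respectively;
- $\psi^+$ has no zero on $\partial S$.

The group $\mathcal G=\{f:S\to \mathrm U(1): if^{-1}df\in\mathcal A\}\cong \mathrm U(1)\times H^1(S;\mathbb Z)$ acts freely and properly by
$$(a,\psi^+,\psi^-)\mapsto(a+if^{-1}df,\ f\psi^+,\ f^{-1}\psi^-).$$
On the quotient Hilbert manifold consider the section
$$s=\big(\partial u-\psi^+\otimes\psi^-,\ \log|\psi^+|\,\big|_{\partial S}\big)\in\mathcal F\oplus H^{5/2}(\partial S;\mathbb R).$$

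A zero of $s$ lies over a solution, and $\psi^\pm$ span line subbundles $\ell^\pm$ determined by $u$.

An immersed solution lies under exactly one zero. Indeed, write $\psi^+=h\sigma$, where $\sigma$ is a nowhere zero $\nabla$-holomorphic section of $\ell^+$ and $h$ has no zeros. Holomorphicity of $\psi^+$ says $d\arg h+a=*d\log|h|$. So $\log|h|$ is the harmonic function with the prescribed boundary values, and $(a,\arg h)$ is determined up to $\mathcal G$.

**Step 2: the zero set is compact.** Lemma 2 controls $(t,j,u)$, and modulo $\mathcal G$ we may take $a$ bounded. We have $\Delta\log|\psi^\pm|\ge-C$, with bounded boundary values. So $\psi^\pm$ are bounded, and so are all their derivatives in the interior.

On a fixed collar of $\partial S$ we have $|\psi^+||\psi^-|=|\partial u|\ge c>0$, so $\log|\psi^+|$ is bounded there. It vanishes on $\partial S$, and its Laplacian is given by the curvature of $\ell^+$. It is therefore bounded in $C^\infty$. So is the holomorphic section $\psi^+$ of $\ell^+$, and hence so is $\psi^-$.

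**Step 3: $s$ is Fredholm at its zeros.** Fix $t$. We first show that $DQ$ has index $0$.

Let $r:\mathcal Q\to H^{5/2}(\partial S;\mathbb R)$ take the imaginary part of a quadratic differential along the boundary. By Riemann–Roch it has index $-3\chi(S)=\dim\mathcal T$. Up to a nowhere zero factor, $r\circ Q=\langle\partial_\nu u,\mathbf t(u)\rangle$. For fixed $j$, its linearization is the boundary operator of a self-adjoint elliptic problem, namely the linearized harmonic map equation with Dirichlet conditions normal to $L_t$ and a Robin condition along $L_t$. So $r\circ DQ$ has index $\dim\mathcal T$ when $j$ varies, and $DQ$ has index $0$.

Put $q(\Phi)=g(\Phi,\partial u)$. At a zero, the first component $s_1$ of $s$ satisfies $DQ=2q\circ Ds_1$. Holomorphic bundles on $S$ are trivial and their extensions split. So there are holomorphic frames in which $\psi^\pm=(p_\pm,0)$, where the functions $p_\pm$ have finitely many zeros, none on $\partial S$. In these frames
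$$\dot\psi^+\otimes\psi^-+\psi^+\otimes\dot\psi^-=\begin{pmatrix}p_-\dot\psi^+_1+p_+\dot\psi^-_1&p_+\dot\psi^-_2\\ p_-\dot\psi^+_2&0\end{pmatrix},\qquad q(\Phi)=(\text{unit})\,p_+p_-\Phi_{22}.$$

Thus $q$ has closed image of finite codimension, and the first map has image of finite codimension in $\ker q$. The kernel of the first map contains the pairs $(f\psi^+,-f\psi^-)$, $f$ holomorphic, with finite codimension. On these pairs the second component of $Ds$ is $f\mapsto\operatorname{Re}f|_{\partial S}$, which is Fredholm.

So $Ds$ restricts to a Fredholm map from the variations fixing $(j,u)$ to $\ker q\oplus H^{5/2}$. On the quotients it induces $\frac12DQ$. Hence $Ds$ is Fredholm.

If $u$ is immersed, then $p_\pm$ are units. In that case $q$ is onto, and the restricted map is an isomorphism, by the linear version of the last paragraph of Step 1. So $Ds$ has index $0$ and kernel $\ker DQ$.

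At the given solution for $\iota_0$ this kernel is zero. The normal part of a kernel element is a Jacobi field vanishing on $\partial S$, so it vanishes. The element is then an infinitesimal reparametrization tangent to the slice $\mathcal T$, and is zero.

**Step 4: a locally constant integer.** Let $b^\pm$ be the number of zeros of $\psi^\pm$, with multiplicity, so that $b=b^++b^-$. Label the spin bundles so that $\ell^+\otimes\mathbb S^-=T_u^{1,0}\oplus N_u^{1,0}$. Taking determinants gives $(\ell^+)^2=T_u\otimes_{\mathbb C}N_u$.

Relative to the boundary section given by $\mathbf t$ and $\mu$, this bundle has degree $\chi(S)+b+e^\perp$. Let $w$ be the winding number of $(\psi^+)^2$ against that section. Then $2b^+=\chi(S)+b+e^\perp+w$. Hence
$$d:=e^\perp-b^++b^-=-\chi(S)-w$$
is locally constant on $s^{-1}(0)$. If $d=0$, the solution is balanced.

**Step 5: parity.** Now let $t$ vary. Let $Z$ be the set of zeros at which $d=0$ and $Ds$ has index $1$. It is compact and open in $s^{-1}(0)$. Over $t=0$ it consists of one transverse zero.

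Suppose $Z$ has no point over $t=1$. Near $Z$, add to $s$ a small generic combination of finitely many sections that span the cokernels. The zero set becomes a compact 1-manifold with exactly one boundary point, which is impossible. ∎

## 4. Twisted ribbons and the proof of Theorem D

Let $\iota$ be a page, and let $G$ be a trivalent spine of $\iota(S)$. After an isotopy, near each vertex $v$ the surface is the image under $\exp^Y_v$ of a plane, and $G$ is the image of three rays at angles $120^\circ$.

Let $D\subset\mathbb R^2$ be the 1-neighbourhood of three such rays, enlarged to round off its three corners. Do the rounding within distance $10$ of the origin, so that the boundary curves are convex with curvature at most $1/2$.

Let $N\to\infty$ and put $\varepsilon=N^{-3/2}$. Thus $\varepsilon N\to0$ and $\varepsilon N^2=N^{1/2}$.

On a unit speed edge $\gamma:[0,l]\to Y$, take a positive orthonormal frame $(\gamma',w_0,w_1)$ of $Y$ with $w_0$ tangent to $\iota(S)$. Choose $N_\gamma=N+O(1)$ with $N_\gamma l\in4\pi\mathbb Z$, and form the band
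$$\exp^Y_{\gamma(x)}\big(s\,(\cos (N_\gamma x)\,w_0+\sin (N_\gamma x)\,w_1)\big),\qquad |s|\le\varepsilon .$$
Near a vertex use $\exp^Y_v(\varepsilon D)$ instead. Join the two by a cutoff at distances between $10\varepsilon$ and $20\varepsilon$ from $v$, where after rescaling by $1/\varepsilon$ they differ by $o(1)$ in $C^\infty$.

Call the resulting surface $R_N\subset Y$. In this section $L=\partial R_N$, $\mu$ is the normal of $R_N$, and $\eta$ is its inward conormal. We use three properties.

**(R1)** $R_N$ is isotopic to $\iota(S)$.

**(R2)** Rescaled by $1/\varepsilon$ about any points of $G$, the surfaces $R_N$ subconverge smoothly to a planar domain $D'\subset\mathbb R^2\subset\mathbb R^4$. It is either a strip of width $2$ or a copy of $D$.

**(R3)** Outside the $20\varepsilon$-balls about the vertices, $\mathbf k=\varepsilon N^2(\eta+o(1))$. There $\mu$ turns about $\mathbf t$ at rate $(1+o(1))N$, always in the same sense. Inside these balls, $|\mathbf k|+|\nabla\mu|=O(1/\varepsilon)$.

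Properties (R2) and (R3) follow by differentiating the formula. Property (R1) is the light bulb trick. The arc dual to an edge is cut out by a sphere. A neighbourhood $S^2\times[0,1]$ of this sphere meets the surface in $(\text{arc})\times[0,1]$ and meets $G$ in $\{\text{pole}\}\times[0,1]$. Rotating $S^2\times\{x\}$ through $4\pi x$ about the pole adds two full twists to that edge. This map is isotopic to the identity, because $\pi_1\mathrm{SO}(3)=\mathbb Z/2$.

By (R1) and Proposition 3, Theorem D follows from the next result.

**Proposition 4.** *For large $N$, the surface $R_N$ has exactly one balanced solution. It is embedded and has no nonzero normal Jacobi field vanishing on the boundary.*

*Proof.* In Steps 1–3, $u=u_N$ is any sequence of balanced solutions.

**Step 1: the conormal follows the ribbon.** Put $I=\int_L\langle\eta,\nu\rangle$, so that $I\le|L|$. Lemma 1(a) and (R3) give
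$$\operatorname{Area}(u)+b+\int(\kappa_+^2+\kappa_-^2)=O(N^{1/2}),\qquad \min_\pm\int\kappa_\pm^2\le\varepsilon N^2\,(I+o(1)). \tag{3}$$

Choose $F$ along $L$ with $\langle\nabla_{\mathbf t}F_3,F_4\rangle=O(1)$. By (R2), $L$ has an embedded tubular neighbourhood of radius $r=(1-o(1))\varepsilon$. Extend $F$ to it by radial parallel transport. Then $|\nabla F|=O(1/\varepsilon)$ within $O(\varepsilon)$ of the vertices, and $|\nabla F|=O(N^{1/2})$ elsewhere.

By (R3), $2\pi|m|=(1+o(1))N|L|$. Since $|e^\perp|\le b$, every term in Lemma 1(b) other than $2\pi m$ and $B$ is $O(N^{1/2})$. Therefore
$$|B|=(1+o(1))\,N|L|. \tag{4}$$

Near the branch points, replace the induced metric by a slightly larger smooth conformal metric. This can be done so that the total absolute curvature remains $O(N^{1/2})$, by replacing $\log|z|$ with a smoothed maximum of $\log|z|$ and a constant. Denote the new metric by a hat, and put $\zeta=(1-\hat d(\cdot,\partial S)/r)_+$.

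Along a geodesic normal to $\partial S$, the area density $\mathcal J$ satisfies $\mathcal J''=-\hat K\mathcal J$, $\mathcal J(0)=1$ and $|\mathcal J'(0)|\le|\mathbf k|$. Up to time $r$ or the cut time, whichever comes first, this gives
$$\mathcal J\le1+r|\mathbf k|+r\int|\hat K|\mathcal J .$$
Integrate over a subset $L'\subset\partial S$. The part of $\operatorname{supp}\zeta$ whose nearest boundary point lies in $L'$ has area at most $r|L'|+Cr^2N^{1/2}$. We apply this to $L'=\partial S$, and to the arcs of length $O(\varepsilon)$ near the vertices. It follows that
$$\int|\nabla\zeta|^2\le(1+o(1))\frac{|L|}{\varepsilon},\qquad \int\big(|\nabla\zeta||\nabla F|+\zeta|\nabla F|^2\big)=O(N^{1/2}).$$

Now Lemma 1(c), Cauchy–Schwarz and (3) give
$$|B|\le N\sqrt{|L|\,(I+o(1))}+O(N^{1/2}).$$
Comparison with (4) yields $I=|L|-o(1)$, that is, $\int_L|\nu-\eta|^2\to0$. Since $\eta\perp\mathbf n$, estimate (1) shows that the area of $u$ in $\mathcal C$ tends to zero. By the monotonicity formula and connectedness,
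$$\delta:=\max\{\varepsilon,\ \max_S d(u,G)\}\to0 .$$

**Step 2: confinement at scale $\varepsilon$.** We define a vector field $X$ on the $\delta$-neighbourhood of $G$. Near a vertex $v$, let it be $\nabla\frac12d(\cdot,v)^2$. Along an edge, take Fermi coordinates $(x,y)$ with $x$ measured from the nearer vertex, and let
$$X=y\cdot\partial_y+\delta\,h(x/\delta)\,\partial_x .$$
Here $h$ is a fixed compactly supported function with $h(x)=x$ on $[0,10]$ and $h'\ge-1/2$. On $5\delta\le x\le10\delta$ the two fields differ by $O(\delta^2)$, and we patch them there.

We have $|X|\le C\delta$, and $\operatorname{div}_PX\ge1/3$ for every 2-plane $P$. Moreover
$$|\langle X,\nu\rangle|\le C\varepsilon+o(\delta)\quad\text{on }L.$$
Indeed, $|X|=O(\varepsilon)$ within $20\varepsilon$ of a vertex. Elsewhere on $L$ we have $|y|=O(\varepsilon)$, and $\partial_x$ makes an angle $o(1)$ with $L$.

Apply the first variation formula to $\phi X$, where $\phi=\exp(-c\,d(\cdot,p)/\delta)$ and $c$ is a small constant. Since $\int_L\phi\le C\delta$, we obtain, for every point $p$,
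$$\operatorname{Area}(u^{-1}B_\delta(p))\le C\varepsilon\delta+o(\delta^2).$$
If $\delta/\varepsilon\to\infty$ along a subsequence, this contradicts monotonicity at a point farthest from $G$. So $\delta=O(\varepsilon)$, and $u$ has area $O(\varepsilon^2)$ in every $\varepsilon$-ball.

**Step 3: $u$ is a small graph.** Rescale by $1/\varepsilon$ about arbitrary points of $G$. A subsequence converges to a varifold $\mathbf v$ in $\mathbb R^4$. It has linear area growth, lies within bounded distance of $D'$, and has first variation bounded by arclength on $\partial D'$.

Let $z$ be the component of the position vector normal to $\mathbb R^2$. Testing with $\phi^2z$, which vanishes on $\partial D'$, gives
$$\int\phi^2|\nabla^P z|^2\,d\mathbf v\le4\int|z|^2|\nabla\phi|^2\,d\mathbf v .$$
By linear growth, the right side tends to zero for cutoffs $\phi$ on larger and larger balls. So the planes of $\mathbf v$ are parallel to $\mathbb R^2$.

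Stationarity now says that, away from $\partial D'$, the weight of $\mathbf v$ is locally invariant under translations parallel to $\mathbb R^2$. Since its support stays near $D'$, it is a constant multiple $\vartheta$ of area on $D'$. The first variation bound gives $\vartheta\le1$. The limiting current has boundary $\partial D'$, so $\vartheta\ge1$.

Allard's interior and boundary regularity theorems [Al], followed by Schauder estimates, now give smooth convergence with multiplicity one. The base points were arbitrary. Hence $u$ is an embedding, and its image is the graph of a normal section over $R_N$ that vanishes on $L$ and has rescaled $C^{2,\alpha}$ norm $o(1)$.

**Step 4: existence and uniqueness.** By (R2), the rescaled mean curvature of $R_N$ tends to zero in $C^{0,\alpha}$. The rescaled linearized operators, with Dirichlet conditions, have uniformly bounded inverses. Otherwise a limit would give a nonzero bounded harmonic function on $D'$ vanishing on $\partial D'$, and there is none.

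By the inverse function theorem, there is exactly one minimal graph in a $C^{2,\alpha}$ ball of fixed small radius. Its norm is $o(1)$ and its linearization is invertible. It lies in $W$ by the maximum principle. The field $\mu$, transported to the graph, is nowhere tangent to it, so $e^\perp=0$. It therefore gives a balanced solution.

By Step 3, every balanced solution is an embedding with this image. Two such solutions differ by a diffeomorphism of $S$ that induces an inner automorphism of $\pi_1S$. This diffeomorphism is isotopic to the identity, so the two solutions coincide. ∎

## 5. Proof of Theorem C

The end of $\operatorname{int}W$ has a collar over $Y$ and a collar over the circle bundle of $E$. So these two 3-manifolds are homotopy equivalent, compatibly with their orientations and their maps to $W$. By the Poincaré conjecture and Waldhausen's theorem [Wa], we may identify $Y$ with the circle bundle $\pi:Y\to\Sigma$.

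Fix a nonseparating simple closed curve $c\subset\Sigma$ and a section $\gamma\subset Y$ over it. Let $S_n$ be the union of $n$ consecutive copies of $\Sigma$ cut along $c$, inside the dual infinite cyclic cover. It has two boundary curves, and $\chi(S_n)=n\chi$.

Put $\Gamma=\pi_1\Sigma$, $\Gamma_n=\pi_1S_n$ and $W'=\widetilde W/\Gamma_n$. Then $\partial W'$ is a circle bundle over $\Sigma'=\widetilde\Sigma/\Gamma_n$, which is $S_n$ with two open collars attached. Let $Y_n\subset\partial W'$ be the part over $S_n$. Let $L\subset\partial Y_n$ consist of the two lifts of $\gamma$.

**A compact convex manifold.** The group $\Gamma_n$ is quasiconvex, so it has a compact convex core [Bw2]. Away from the core, the squared distance to it is strictly convex, and it can be smoothed keeping this property [GW]. Intersect $W'$ with a large sublevel set, and round the corner using a regularized maximum with $\rho$. This gives a convex manifold $W_n\subset W'$ with $\pi_1W_n=\Gamma_n$, whose boundary contains a neighbourhood of $Y_n$ in $\partial W'$.

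**Lemma 5.** *The manifold $\partial W_n$ is obtained from $Y_n$ by attaching two solid tori whose meridians are fibres.*

*Proof.* Let $S^3_\infty$ be the ideal boundary of the universal cover of $W^+$. It contains the limit sets $\partial\Gamma_n\subset\partial\Gamma\cong S^1$. Outward normal rays give homeomorphisms
$$\partial W_n\cong(S^3_\infty\setminus\partial\Gamma_n)/\Gamma_n,\qquad \partial W'\cong(S^3_\infty\setminus\partial\Gamma)/\Gamma_n,$$
and these agree on $Y_n$. So $\partial W_n$ is the union of a copy of $\partial W'$ and the two topological circles $(\partial\Gamma\setminus\partial\Gamma_n)/\Gamma_n$.

A closed one-dimensional set separates no connected open subset of a 3-manifold. Also $\partial W'\setminus\operatorname{int}Y_n$ consists of two copies of $T^2\times[0,\infty)$. Hence $\partial W_n\setminus\operatorname{int}Y_n$ has two components $U_0,U_1$, each bounded by a torus, and $\pi_1\partial U_i\to\pi_1U_i$ is onto.

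Thus $\pi_1U_i$ is abelian, and it has rank one by duality. The loop theorem and the Poincaré conjecture show that $U_i$ is a solid torus. Its meridian dies in $\Gamma_n$, so it is the fibre. ∎

**A page with boundary $L$.** Choose a section $\sigma:S_n\to Y_n$. It is a page, because the annulus over an arc, capped by two meridian discs, is the required sphere.

By Lemma 5, we can identify $\partial W_n$ with the boundary of the closed disc bundle over $S_n$. Move $\sigma(\partial S_n)$ radially to the zero section over $\partial S_n$, and then radially out to $L$. Extending this to an ambient isotopy gives a page $\iota$ with boundary $L$.

Along $L$, let $F_3$ be the normal to $\partial Y_n$ that points into $Y_n$. The resulting frames $F$ are lifts of two fixed frames near $\gamma\subset W$.

The isotopy shows that $m$ is the winding number of $\sigma$ relative to $\gamma$ in $E|_{\partial S_n}$. The Euler number of $E|_{S_n}$ is $0$ relative to $\sigma$, and it is $ne$ relative to $\gamma$. Therefore
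$$m=-ne .$$

**The estimate.** Theorem D gives a balanced solution $u_n$ for $\iota$ in $W_n$. All constants below are independent of $n$, because $L$, $F$ and $\rho$ are lifted from $W$. Lemma 1(a) gives
$$\operatorname{Area}(u_n)+\int(\kappa_+^2+\kappa_-^2)=O(n).$$

Let $\zeta$ be a fixed cutoff function near $L$, composed with $u_n$. Estimate (1), applied with the lifted function $\rho$, shows that $\operatorname{supp}\zeta$ has bounded area. So Lemma 1(c) gives, for each sign,
$$|B|\le\int\kappa_\pm^2+O(\sqrt n).$$

Adding and subtracting parts (a) and (b) of Lemma 1, we get
$$2\pi(n\chi+b\pm e^\perp)=\int(K\pm K^\perp)-\int\kappa_\pm^2\pm2\pi m\mp B+O(1).$$
Since $b\pm e^\perp\ge0$ and $m=-ne$, it follows that
$$2\pi n(\chi\pm e)\le\int(K\pm K^\perp)+O(\sqrt n). \tag{5}$$

The projection of $u_n$ to $W$ is a cycle, because its boundary is $\gamma-\gamma$. Its class is $n[\Sigma]$. To see this, extend $\pi$ to a homotopy equivalence $W\to\Sigma$ and lift it to $W'\to\Sigma'$. The image of $u_n$ is a chain in $\Sigma'$ with boundary $\partial S_n$. Since $H_2(\Sigma')=0$, it is homologous to $S_n$.

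Let $V_n$ be $1/n$ times the area measure of $u_n$, pushed forward by the tangent plane map to the oriented 2-planes of $W$. The masses are bounded. By (5), any weak limit $V$ has the required properties.

For the last assertion put $\lambda=\max\{1,\frac23(\Lambda-1)\}$. Berger's inequality gives $|K^\perp|\le\frac23(\Lambda-1)\le-\lambda K$. Combining the two inequalities with weights $(\lambda+1)/2$ and $(\lambda-1)/2$, in either order, gives
$$2\pi(\lambda\chi\pm e)\le\int(\lambda K\pm K^\perp)\,dV\le0. \qquad∎$$

## 6. Proofs of Theorems A and B

In $\mathbb H^4$ we have $K=-1$ and $K^\perp=0$. In $\mathbb H^2_{\mathbb C}$ we have $K=-1-3\omega(P)^2$ and $K^\perp=1-3\omega(P)^2$. Thus
$$K+K^\perp=-6\,\omega(P)^2,\qquad K-K^\perp=-2,\qquad|\omega(P)|\le1 .$$

**Lemma 6.** *Let $M$ be a manifold as in Theorem A or B, and let $\delta>0$. Then $M$ is diffeomorphic, preserving orientation, to the interior of a convex manifold $W$ on which these curvature formulas hold up to an error $\delta$. In the complex case, $\omega$ is a closed form on $W$ in the original cohomology class.*

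*Proof.* Let $f_1$ be the squared distance to the convex core. If there are no cusps, smooth $f_1$ and take $W=\{f_1\le1\}$.

Otherwise this set is compact outside finitely many cusps. Since $\pi_1M$ is a surface group, each cusp is a horoball modulo a cyclic group $\langle p\rangle$. The parabolic $p$ preserves a totally geodesic plane $\Pi$. In $\mathbb H^4$, this plane lies over the axis of the Euclidean screw motion. In $\mathbb H^2_{\mathbb C}$, it is a real plane if $p$ is a non-vertical Heisenberg translation, and a complex line otherwise. Let $f_2=d(\cdot,\Pi)^2$, and let $h$ be the Busemann function increasing into the cusp.

By geometric finiteness, the limit set minus the fixed point is compact modulo $p$. So, seen from points of $\Pi$ deep in the horoball, the limit set converges to $\partial\Pi$. Convex hulls vary continuously [Bw1]. Hence $f_1-f_2\to0$ as $h\to\infty$, uniformly where either function is at most $4$.

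Take a smooth step function $\beta$ that goes from $-1$ to $1$. For small $a>0$ and any $h_0$, the function $f_2+a\beta(h-h_0)$ is strictly convex near its level $1$. For large $h_0$, its regularized maximum with the smoothed $f_1$ interpolates between $f_1$ and $f_2+a$. So we may assume that, deep in each cusp, our convex set is a tube of constant radius about $\Pi/\langle p\rangle$.

Write $p=\lim p_i$, where the isometries $p_i$ preserve $\Pi$ and act hyperbolically on it. Fix a compact slab of our tube, lying over the region between two horocycles. For large $i$, it is arbitrarily $C^\infty$-close to a slab of the tube of the same radius about the cylinder $\Pi/\langle p_i\rangle$.

Interpolate between the two metrics on this slab. Continue along the second tube, past its closed geodesic and into the funnel. Cut the funnel off by a large tube about that geodesic, and round the corner. The result is compact and convex, its interior is diffeomorphic to $M$, and its curvature is as close to the model as we wish.

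The slab is homotopy equivalent to a circle. So in the complex case the two Kähler forms differ there by the differential of a small 1-form, and we interpolate by cutting off that 1-form. ∎

Apply Theorem C to this $W$, and let $A$ be the mass of $V$. Some closed 2-form has nonzero integral over $\Sigma$, so $A>0$.

*Proof of Theorem A.* For both signs, $2\pi(\chi\pm e)\le-(1-2\delta)A$. This is negative for small $\delta$. ∎

*Proof of Theorem B.* Put $I=\int\omega(P)^2\,dV$. Theorem C gives
$$2\pi(e-\chi)\ge(2-\delta)A,\qquad -2\pi(e+\chi)\ge6I-\delta A .$$
The first inequality shows that $e>\chi$, and it bounds $A$ independently of $\delta$. Since $\int\omega(P)\,dV=\pi\tau/2$, we also have
$$\tfrac\pi2|\tau|\le(1+\delta)A,\qquad \tfrac{\pi^2}4\tau^2\le AI .$$
Letting $\delta\to0$, we obtain $|\tau|/2\le e-\chi$ and $\frac34\tau^2\le(e-\chi)(-e-\chi)=\chi^2-e^2$. ∎
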